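\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\def\C{\mathbf{C}}
\def\bC{\mathbf{\overline{C}}}
\def\Q{\mathbf{Q}}
\def\Z{\mathbf{Z}}
\def\P{\mathbf{P}}
\def\k{\mathbf{k}}
\def\O{\mathcal{O}}
\def\gm{\mathfrak{m}}
\def\gp{\mathfrak{p}}
\def\Gal{\mathrm{Gal}}
\def\Spec{\mathrm{Spec}\,}
\begin{document}
\title{Invariant curves and intersections with orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\begin{abstract}
We prove the dynamical Mordell--Lang conjecture for curves not contained
in a fiber, in any dimension, for maps which are finite on fibers and
semiconjugate to a rational function of degree at least two. For
coordinatewise actions of rational functions we prove the conjecture for
all subvarieties, with uniform bounds.

Keywords: invariant curves, semiconjugacy, dynamical Mordell--Lang
conjecture.

MSC 37P55, 37F10, 30D05.
\end{abstract}

Fatou closed his memoir \cite{F} with the problem of describing the
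analytic curves invariant under a rational function $f$. Eremenko
\cite{E} proved that, under some assumptions on the dynamics, a Jordan
curve with this property comes from a semiconjugacy
\begin{equation}\label{semi}
h\circ g=f^n\circ h,
\end{equation}
and is algebraic unless $f$ is a Latt\`es map. Further examples of
invariant curves coming from (\ref{semi}) were found by M\"uller
\cite{M} and Sun \cite{S}. A real algebraic curve in the sphere defines
a complex curve in the product of two spheres. The complex curves
invariant under maps $(f_1(x),f_2(y))$ were described by Medvedev and
Scanlon \cite{MS} and by Pakovich \cite{P1}.

How much does one need to know about an algebraic curve to conclude that
it is invariant? Suppose that a single orbit of $f$ has infinitely many
points on a circle. The visits may be separated by longer and longer
gaps, and still one expects the circle to be invariant under an iterate.
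This is an instance of the dynamical Mordell--Lang conjecture of Ghioca
and Tucker \cite{GT}: the times at which an orbit of an algebraic map
visits a subvariety form the union of a finite set and finitely many
arithmetic progressions. For an irreducible curve, it says that the
curve is invariant under an iterate as soon as it contains infinitely
many points of an orbit.

The conjecture was proved for \'etale maps by Bell, Ghioca and Tucker
\cite{BGT}, and for polynomial maps of the plane over $\overline\Q$ by
Xie \cite{X1}. Ghioca and Xie \cite{GX} proved it for skew products
$(f(x),A(x)y)$ which are linear in $y$, when $\deg f\geq2$. Xie, Yang
and Zheng \cite{XYZ} settled the product of an affine curve and a
projective curve over $\overline\Q$, and Yang and Zheng \cite{YZ} study
curves under regular polynomial maps. For coordinatewise actions of
rational functions, the conjecture was established in \cite{B6} over
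number fields when at most one of the critical points has an infinite
orbit; see also \cite{BGKT,P3}. These actions are the subject of the
recent preprint of Zhang \cite{Z} as well. I know it only from a part of
its introduction, and whatever is proved there has priority over
Theorem~2 below.

Our main result allows any dimension and any degree in the fibers, and
makes no assumption on the critical orbits. Let $X$ be a complex
quasi-projective variety, $F:X\dashrightarrow X$ a rational map,
$\pi:X\to\bC$ a morphism and $f$ a rational function, with
$$\pi\circ F=f\circ\pi.$$
We say that $F$ is {\em finite on fibers} if for some non-empty Zariski
open set $U\subset\bC$ the restriction
\begin{equation}\label{fin}
F:\pi^{-1}(f^{-1}(U))\to\pi^{-1}(U)
\end{equation}
is a finite morphism. Orbits are always assumed to avoid the
indeterminacy set.
\vspace{.1in}

\noindent
{\bf Theorem 1.} {\em Suppose that $\deg f\geq2$ and that $F$ is finite
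on fibers. Let $C\subset X$ be an irreducible algebraic curve on which
$\pi$ is not constant. If $C$ contains infinitely many points of an
orbit of $F$, then $C$ is invariant under an iterate of $F$.}
\vspace{.1in}

Every surjective endomorphism of a projective variety is finite, so the
theorem applies to it whenever it is semiconjugate to such an $f$. It
also applies to $F(x,y)=(f(x),g_x(y))$, where $g_x$ is an endomorphism
of $\P^N$, a finite polynomial map of $\C^N$, or a polynomial
automorphism of $\C^N$, with coefficients rational in $x$. For curves
contained in the fibers of a surface the conjecture is trivial. So we
obtain the full conjecture for all dominant rational maps
$(f(x),g(x,y))$ of the plane with $\deg f\geq2$.

When the variables separate, we can treat subvarieties of every
dimension, and bound the number of sporadic visits.
\vspace{.1in}

\noindent
{\bf Theorem 2.} {\em Let $f_1,\dots,f_N$ be non-constant rational
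functions, and
$$\Phi(x_1,\dots,x_N)=(f_1(x_1),\dots,f_N(x_N)).$$

a) For every $a\in\bC^N$ and $\delta\geq1$ there are positive integers
$m$ and $M$ with the following property. If $V\subset\bC^N$ is defined
by equations of degree at most $\delta$ in each variable, then the set
$\{n\geq0:\Phi^n(a)\in V\}$ differs from a union of residue classes
modulo $m$ by at most $M$ elements.

b) Suppose that no $f_i$ has a periodic critical point, and let $K$ be a
finitely generated field containing the coefficients of the $f_i$. Then
the same $m$ and $M$ serve for all points $a$ of degree at most $\delta$
over $K$.}
\vspace{.1in}

\noindent
{\bf Corollary.} {\em Let $f$ be a rational function of degree at least
two, and $\gamma$ an irreducible real algebraic curve containing
infinitely many points of an orbit of $f$. Then (\ref{semi}) holds with
some $n\geq1$, where $g$ is an endomorphism of a sphere or a torus $S$
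commuting with an anti-conformal involution $s$, and $h:S\to\bC$ maps
the fixed set of $s$ onto $\gamma$, up to finitely many points. If
$\gamma$ is a circle, then $f^n(\gamma)\subset\gamma$.}
\vspace{.1in}

Both theorems are proved by finding a $p$-adic field in which the orbit
can be continued backwards indefinitely. In Theorem~1 the backward orbit
is found on the successive preimages of $C$. In Theorem~2 the prime is
found by the method of \cite{B6}, to which we add an argument with the
inertia group that handles any number of critical orbits.
\vspace{.1in}

{\em Proof of Theorem 1.} We begin with two lemmas which will be used in
both proofs. Let $E$ be a finite extension of $\Q_p$, with $p$ odd, let
$\O$ be its ring of integers and $\gp$ the maximal ideal. By
$\O\langle u\rangle$ we denote the ring of power series, in one or
several variables, whose coefficients lie in $\O$ and tend to zero.
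Strassman's theorem says that a non-zero series
$\sum b_it^i\in\O\langle t\rangle$ has at most $i_0$ zeros in $\O$,
where $i_0$ is the last index at which $|b_i|$ is maximal.

The first lemma is a variant of Poonen's interpolation theorem
\cite{Po}; compare Xie's description of $p$-adic attractors in
\cite{X2}.
\vspace{.1in}

\noindent
{\bf Lemma 1.} {\em Let $G:\gp^n\to\gp^n$ be given by power series with
coefficients in $\O$, and let $z\in\gp^n$ have an infinite backward
orbit in $\gp^n$. Then there is $m\geq1$ such that for every power
series $\phi$ with coefficients in $\O$, the function
$k\mapsto\phi(G^{km}(z))$, $k=0,1,\dots$, is given by an element of
$\O\langle k\rangle$.

If the matrix $G'(0)$ is invertible over $\O$, one can choose $m$ so
that $\phi(G^{km}(z+pu))$, $u\in\O^n$, is given by an element of
$\O\langle u,k\rangle$.}
\vspace{.1in}

{\em Proof.} The map $G$ acts on the finite set of residues modulo
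$p^2$, and an infinite backward orbit in a finite set lies on a cycle.
Let $m$ be a multiple of the length of this cycle. Then $G^m(z)$, and
every $m$-th point of the backward orbit, are congruent to $z$ modulo
$p^2$. Put
$$H(u)=\bigl(G^m(z+pu)-z\bigr)/p.$$
By Taylor's formula the components of $H$ belong to
$\O\langle u\rangle$, and $H(u)\equiv Au\pmod p$ with $A=(G^m)'(z)$.
Some power of $A$ is idempotent modulo $p$. Replacing $m$ by a multiple,
we obtain $H\circ H\equiv H\pmod p$.

Let $\Theta\psi=\psi\circ H$. The operator $\Theta(\Theta-1)$ maps
$\O\langle u\rangle$ into $p\O\langle u\rangle$. For every $j$ the
backward orbit provides $u_j\in\O^n$ with $H^j(u_j)=0$, and therefore
$$\bigl((\Theta-1)^j\psi\bigr)(0)=
\bigl(\Theta^j(\Theta-1)^j\psi\bigr)(u_j)\in p^j\O.$$
Take $\psi(u)=\phi(z+pu)$. The numbers $p^j/j!$ belong to $\Z_p$ and
tend to zero, so the first assertion follows from Newton's formula
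$$\psi(H^k(u))=\sum_{j\geq0}\binom kj\bigl((\Theta-1)^j\psi\bigr)(u)$$
with $u=0$. If $G'(0)$ is invertible, then $A$ is invertible and
idempotent modulo $p$, so $H(u)\equiv u$. Then
$(\Theta-1)^j\psi\in p^j\O\langle u\rangle$, and the same formula gives
the second assertion. The lemma is proved.
\vspace{.1in}

All our data will be defined over a finitely generated field
$K\subset\C$. The letter $R$ will denote a finitely generated ring,
smooth over $\Z$, with fraction field $K$. Every finite subset of $K$
lies in such a ring. By enlarging $R$ we can therefore arrange that,
modulo every maximal ideal, finitely many given points of $\P^1(K)$
remain distinct, given rational functions have good reduction (keep
their degrees), and the characteristic exceeds a given bound. The
residue fields of $R$ are finite. The next lemma is a standard variant
of the embedding theorem of Lech and Cassels.
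\vspace{.1in}

\noindent
{\bf Lemma 2.} {\em For every maximal ideal $\gm$ of $R$ there is an
embedding of $R$ into the ring of integers $\O$ of a $p$-adic field such
that $\gm=R\cap\gp$.}
\vspace{.1in}

{\em Proof.} Let $\O$ be the ring of Witt vectors of $R/\gm$. By
smoothness, the completion of $R$ at $\gm$ is $\O[[t_1,\dots,t_r]]$.
Each non-zero element of $R$ becomes a non-zero series, whose zero set
in $\gp^r$ is closed and nowhere dense. As $R$ is countable, Baire's
theorem gives a point outside all these sets. Evaluation at this point
is the required embedding.
\vspace{.1in}

Now let $z_n=F^n(z_0)$ be the orbit in Theorem~1, and $b_n=\pi(z_n)$.
Since $\pi$ is not constant on $C$, the sequence $b_n=f^n(b_0)$ takes
infinitely many values, so its terms are distinct. We shrink $U$ so that
$C$ is finite over $U$, and discard finitely many terms of the orbit so
that all $b_n$ lie in $f^{-1}(U)$. Choose $K$ over which $X,F,\pi,f,C,U$
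and $z_0$ are defined.

We construct irreducible curves $C_k$ and infinite sets of integers
$I_0\supset I_1\supset\cdots$ such that
$$z_{n-k}\in C_k\quad\mbox{for}\quad n\in I_k.$$
Let $C_0=C$ and $I_0=\{n:z_n\in C\}$. The preimage of $C_k$ under the
finite map (\ref{fin}) has dimension at most one. One of its components
contains $z_{n-k-1}$ for infinitely many $n\in I_k$; its closure is
$C_{k+1}$, and these $n$ form $I_{k+1}$.

Each $C_k$ contains infinitely many points defined over $K$, so it is
defined over $K$. Let $\Gamma_k$ be its smooth projective model. The
theorem of Faltings \cite{Fa} states that a curve of genus at least two
has only finitely many points over a finitely generated field of
characteristic zero. Hence $\Gamma_k$ has genus at most one. The maps
$F$ and $\pi$ induce non-constant maps
$$w_k:\Gamma_{k+1}\to\Gamma_k,\qquad x_k:\Gamma_k\to\P^1,\qquad
x_k\circ w_k=f\circ x_{k+1},$$
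all defined over $K$. The cardinalities of the fibers of (\ref{fin}) are
bounded, so we can fix a number $D\geq2$ with $\deg w_k\leq D$ for all
$k$, and $\deg x_0\leq D$.

A {\em path} is an infinite sequence of points $t_k\in\Gamma_k$ with
$w_k(t_{k+1})=t_k$. We call it {\em exceptional} if none of the points
$x_k(t_k)$ is critical for $f$, while some $x_j$ is ramified at $t_j$.
The use of Faltings' theorem above, and of Galois closures in the next
lemma, follows Cahn, Jones and Spear \cite{CJS} and Pakovich \cite{P2}.
\vspace{.1in}

\noindent
{\bf Lemma 3.} {\em The values $x_0(t_0)$, taken over all exceptional
paths, form a set $B$ of at most four points.}
\vspace{.1in}

{\em Proof.} Regard the function fields $L_k=\C(\Gamma_k)$ as an
increasing sequence, so that $x_k=f(x_{k+1})$. Fix $j$, write
$L_j=\C(x_j,\theta)$, and let $e=[L_j:\C(x_j)]$. We claim that for large
$k$ the extension $L_j(x_k)/\C(x_k)$ has at most four branch points.

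For $k\geq j$ the field $L_j(x_k)=\C(x_k,\theta)$ is contained in $L_k$,
so its genus is at most one. Its degree over $\C(x_k)$ is at most $e$.
By the Riemann--Hurwitz formula there are at most $2e$ branch points.
The Galois closure $\widetilde L_k$ of this extension has the same
branch points and degree at most $e!$. Thus the genus $g_k$ of
$\widetilde L_k$ is bounded independently of $k$.

The minimal polynomial of $\theta$ over $\C(x_k)$ is the same for all
large $k$, and then $\widetilde L_{k+1}=\widetilde L_k(x_{k+1})$. So the
degree $[\widetilde L_k:\C(x_k)]$ is eventually non-increasing, hence
eventually constant. From that point on,
$[\widetilde L_{k+1}:\widetilde L_k]=\deg f\geq2$. If $g_k\geq2$ for
such a $k$, the inequality $g_{k+1}-1\geq2(g_k-1)$ makes the genera
unbounded. Therefore $g_k\leq1$ for large $k$. For a Galois covering of
the sphere by a surface of genus at most one, the orders $\nu$ of the
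branch points satisfy $\sum(1-1/\nu)\leq2$. This proves the claim.

A path determines a place of each $L_k$ and of each of its subfields.
Along an exceptional path, $f^k$ is locally invertible at $x_k(t_k)$, so
$x_0$ and $x_k$ have the same ramification index in every such field
containing both. If $x_i$ is ramified at $t_i$, then $x_0$ is ramified
in $L_i$, and so in every larger field. It follows that for
$k\geq j\geq i$ the point $x_k(t_k)$ is a branch point of
$L_j(x_k)/\C(x_k)$. Five exceptional paths with distinct values
$x_0(t_0)$ have distinct values $x_k(t_k)$ for every $k$. Taking $j$ and
then $k$ large, we contradict the claim. The lemma is proved.
\vspace{.1in}

All points of an exceptional path are algebraic over $K$, because the
ramification points of the $x_j$ are. So the lemma remains valid when
$\C$ is replaced by any algebraically closed extension of $K$.

Next we choose the prime, by forcing the orbit of $b_0$ onto a cycle, as
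in \cite{BGKT,GX}. The function $f$ has infinitely many cycles. Let
$\Xi\subset U\cap\C$ be a cycle of length at least three which contains
no critical point and no point of $B$. Enlarge $K$ to contain $\Xi$,
$B$, the critical points of $f$ and the points outside $U$. Choose $R$
with the following properties.

(i) Modulo every maximal ideal, $f$ has good reduction and the
characteristic exceeds $D$. The points of $\Xi$ remain distinct from
each other, from $\infty$, from $B$, from the critical points and from
the points outside $U$. The multiplier of $\Xi$ is a unit, and
$b_0\in\P^1(R)$.

(ii) The variety $X$, the set $U$ and the map $\pi$ extend to models of
finite type over $R$. For these models (\ref{fin}) is still a finite
morphism, and the closure of $C$ is finite over $U$.

All $b_n$ belong to $\P^1(R)$. The equation $u+v=1$ has finitely many
solutions in units of $R$, by the theorem of Siegel, Mahler and Lang
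\cite{L}. In other words, only finitely many points of $\P^1(R)$ avoid
three given points of $\Xi$ modulo every maximal ideal. So some $b_n$ is
congruent to a point of $\Xi$ modulo some maximal ideal $\gm$, and then
the same holds for all later terms. We embed $R$ in $\O$ by Lemma~2, and
extend the scalars to $E$.

Let
$$\Delta=\coprod_{\xi\in\Xi}\Spec\O[[x-\xi]][1/p].$$
We call its components discs. By the Weierstrass preparation theorem,
the closed points of $\Delta$ are those closed points of $\P^1_E$ which
reduce to $\Xi$, and the completed local rings are the same. By (i), the
function $f$ induces an automorphism of $\Delta$, and $\Delta$ contains
no critical points of $f$ and no points of $B$. We need the following
well-known fact.
\vspace{.1in}

\noindent
{\bf Lemma 4.} {\em Let $Y$ be a connected finite \'etale covering of
$\Spec\O[[s]][1/p]$ whose Galois closure has degree prime to $p$. If $Y$
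has a point over $E$, then the covering has degree one.}
\vspace{.1in}

{\em Proof.} Let $\nu$ be the degree of the Galois closure. Adjoin to
$E$ a $\nu$-th root of a uniformizer, and let $\O'$ be the new ring of
integers. By Abhyankar's lemma, the normalization of $\O'[[s]]$ in the
covering is unramified at the prime of height one containing $p$. It is
unramified at the other primes of height one by assumption, so it is
\'etale by purity of the branch locus \cite[Exp.~X, \S3]{SGA}. A finite
\'etale extension of a complete local ring comes from the residue field.
Thus $Y$ is split by a finite extension of $E$, and by Galois theory it
is obtained by extending the constants from $E$ to a field $E_1$. A
point over $E$ forces $E_1=E$.
\vspace{.1in}

Let $Y_k$ be the fiber product of $x_k:\Gamma_k\to\P^1$ and
$\Delta\to\P^1$. It is regular, and finite and flat over $\Delta$, so it
has finitely many components, each irreducible and mapping onto a disc.
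The maps $w_k$ and $f$ induce a finite map $Y_{k+1}\to Y_k$, which sends
each component onto a component.

For all large $n\in I_k$, the point $z_{n-k}$ is a smooth point of $C_k$
and $b_{n-k}\in\Delta$. So it defines a point of $Y_k$ over $E$. Mark
the components of $Y_k$ which contain infinitely many of these points.
Every $Y_k$ has a marked component, and marked components map onto
marked ones. By K\"onig's lemma there is an infinite chain of marked
components
$$\Delta_0\leftarrow\Delta_1\leftarrow\Delta_2\leftarrow\cdots.$$

We claim that $x_k$ maps $\Delta_k$ isomorphically onto a disc. Every
point of $\Delta_k$ over $\overline E$ belongs to a path lying in this
chain, since the maps in the chain are surjective. All values $x_j(t_j)$
along this path lie in $\Delta$. They are not critical for $f$, and
$x_0(t_0)\notin B$. So the path is not exceptional, and $x_k$ is
unramified on $\Delta_k$. Further, $K(\Gamma_k)$ is obtained from
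$K(x_0)$ by successive extensions of degrees at most $D<p$. Hence its
Galois closure over $K(x_0)$ has degree prime to $p$. The same is then
true over $K(x_k)$, and for the covering $\Delta_k$. Finally, $\Delta_k$
has a point over $E$ because it is marked. Lemma~4 proves the claim.

As $f$ is an automorphism of $\Delta$, all the maps
$\Delta_{k+1}\to\Delta_k$ are isomorphisms. Take a point $z=z_n$ of our
orbit which lies in $\Delta_0$. It is the beginning of a path $(t_k)$
{\em all of whose points are defined over $E$}.

The points $x_k(t_k)$ lie in $\Delta\subset f^{-1}(U)$. Since
(\ref{fin}) is proper, the valuative criterion shows by induction that
the rational map $\Gamma_k\dashrightarrow X$ is defined at $t_k$. The
images of the $t_k$ form a backward orbit of $z$ in $X(E)$. By (i) and
(ii), $z$ is an $\O$-point of the model of $X$, because the closure of
$C$ is finite over $U$. Its backward orbit consists of $\O$-points
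because (\ref{fin}) is finite, and its forward orbit consists of
$\O$-points because (\ref{fin}) is a morphism.

The model has finitely many points over the residue field, so the
reduction of $z$ is periodic. Let $l$ be its period. Embed an affine
neighborhood of this reduction in an affine space over $\O$, so that it
becomes the origin. On the $\O$-points with this reduction, $F^l$ is the
restriction of a map $G$ given by power series with coefficients in
$\O$. The point $z$ has an infinite backward orbit under $G$, and
Lemma~1 gives a number $m$. For each $r\geq0$, the local equations of
$C$ composed with $F^r$ are also restrictions of such power series. By
Lemma~1 and Strassman's theorem,
$$F^{r+klm}(z)\in C$$
holds either for finitely many $k\geq0$ or for all $k\geq0$. As $I_0$ is
infinite, the second alternative occurs for some $r<lm$. Then $F^{lm}$
maps infinitely many points of $C$ into $C$, so $C$ is invariant under
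$F^{lm}$. Theorem~1 is proved.
\vspace{.1in}

{\em Proof of Theorem 2.} Let $\Sigma_i$ be the union of those cycles of
$f_i$ which contain a critical point, and let
$$T_i=\bigl(\{\mbox{critical points of }f_i\}\cup
f_i^{-1}(\Sigma_i)\bigr)\setminus\Sigma_i.$$
These sets are finite, and no point of $T_i$ is periodic. We may assume
that $K$ contains the coefficients of the $f_i$, the sets $\Sigma_i$ and
$T_i$, and in case a) the coordinates of $a$. Choose $R$ so that, modulo
every maximal ideal, the $f_i$ have good reduction, the characteristic
exceeds $2$ and all $\deg f_i$, and the points of $\Sigma_i\cup T_i$
remain distinct.

We denote reduction by a bar. The bound on the characteristic makes
$\bar f_i$ separable, and its critical points are the reductions of the
critical points of $f_i$.
\vspace{.1in}

\noindent
{\bf Lemma 5.} {\em There exist $n\geq1$ and
$\sigma\in\Gal(\overline K/K)$ such that $\sigma$ fixes no point of any
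of the sets $f_i^{-n}(T_i)$.}
\vspace{.1in}

{\em Proof.} Embed $R$ in some $\O$ by Lemma~2, and $\overline K$ in
$\overline E$. We will find $\sigma$ in $\Gal(\overline E/E)$. Let $v$
be the valuation of $\overline E$ with $v(E^*)=\Z$, and $\varpi$ a
uniformizer of $E$. Let $\tau$ be an element of the inertia group whose
image generates the tame inertia group topologically. This means that
$\tau$ acts trivially on the residue field and multiplies
$\varpi^{1/\nu}$ by a primitive $\nu$-th root of unity, for every $\nu$
prime to $p$. We note that
\begin{equation}\label{val}
\tau(y)=y\neq0\quad\mbox{implies}\quad v(y)\in\Z[1/p].
\end{equation}
Indeed, if $v(y)=j/(\nu p^r)$ with $\nu$ prime to $p$, then
$y^{p^r}/(\varpi^{1/\nu})^j$ is a unit. Its residue is fixed by $\tau$,
so $\nu$ divides $j$.

We claim that a point $\alpha\in T_i$ has no infinite backward orbit
whose points are all fixed by $\tau$ and all have periodic reductions.
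Suppose that such an orbit exists. The points of
$f_i^{-1}(\Sigma_i)\setminus\Sigma_i$ have non-periodic reductions, so
$\alpha$ is critical. Let $l$ be the period of $\bar\alpha$. The local
degree $e$ of $\bar f_i^{\,l}$ at $\bar\alpha$ is at least $2$. It is
prime to $p$, being a product of numbers not exceeding $\deg f_i$. By
Hensel's lemma, $f_i^l$ has a fixed point in $\P^1(E)$ congruent to
$\alpha$. In a coordinate over $\O$ centered at this point,
$$f_i^l(y)=\sum_{j\geq1}c_jy^j,\qquad c_j\in\O,\qquad
c_1,\dots,c_{e-1}\in\gp,\quad c_e\notin\gp.$$
So for $v(y)>0$ we have either $v(f_i^l(y))=e\,v(y)$ or
$v(f_i^l(y))\geq v(y)+1$.

Let $y_0=\alpha,y_1,y_2,\dots$ be every $l$-th point of the backward
orbit. A periodic point has only one periodic preimage, so $v(y_j)>0$.
Also $y_j\neq0$, since $\alpha$ is not periodic. The positive numbers
$v(y_j)$ decrease, and therefore $v(y_j)\geq v(y_{j+1})+1$ can hold only
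finitely many times. Thus $v(y_{j+1})=v(y_j)/e$ for all large $j$. This
contradicts (\ref{val}) and proves the claim.

By K\"onig's lemma there is $n_0$ such that no point of the sets
$f_i^{-n_0}(T_i)$ is fixed by $\tau$ and has periodic reduction. Let
$E'$ be the extension of $E$ generated by all points of these sets, and
$\k'$ its residue field. Let $\varphi\in\Gal(\overline E/E')$ be a lift
of the Frobenius automorphism over $\k'$, and put
$$\sigma=\tau\varphi.$$
Suppose that $\sigma$ fixes all points of an infinite backward orbit of
a point of $T_i$. Their reductions lie in the finite set $\P^1(\k')$, so
they are periodic. The point of this orbit which belongs to
$f_i^{-n_0}(T_i)$ is fixed by $\varphi$, and hence by $\tau$. This
contradicts the choice of $n_0$. Another application of K\"onig's lemma
gives $n$, and completes the proof.
\vspace{.1in}

In case a) we may assume that no coordinate $a_i$ of $a$ is preperiodic.
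Indeed, preperiodic coordinates are eventually constant along the
residue classes of a suitable modulus, and substituting constants does
not raise the degrees of the equations. Enlarge $R$ so that the points
$f_i^j(a_i)$, $0\leq j\leq n$, remain outside $\Sigma_i$ modulo every
maximal ideal.

Let $K'$ be the Galois extension of $K$ generated by the sets
$f_i^{-n}(T_i)$. Enlarge $R$ once more, so that its integral closure
$R'$ in $K'$ is \'etale over $R$, and the points of each $f_i^{-n}(T_i)$
remain distinct modulo every maximal ideal of $R'$. Chebotarev's theorem
for finitely generated rings \cite{Se} says that every element of
$\Gal(K'/K)$ is the Frobenius element of some maximal ideal of $R'$.
Apply it to $\sigma$, let $\gm$ be the ideal of $R$ below, and put
$\k=R/\gm$. By good reduction, the set $\bar f_i^{\,-n}(\bar T_i)$ is
the reduction of $f_i^{-n}(T_i)$. The Frobenius automorphism fixes none
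of its points. Thus
\begin{equation}\label{avoid}
\bar T_i\cap\bar f_i^{\,n}\bigl(\P^1(\k)\bigr)=\emptyset
\quad\mbox{for every }i.
\end{equation}
In particular, no point of $\bar T_i$ is periodic. In case b) the sets
$\Sigma_i$ are empty, so no cycle of $\bar f_i$, over any extension of
$\k$, contains a critical point.

In case a), the cycle on which the orbit of $\bar a_i$ lands contains no
critical point. Otherwise this cycle lies in $\bar\Sigma_i$. If $j+1$ is
the first time at which the orbit enters $\bar\Sigma_i$, then $j\geq n$
and $\bar f_i^{\,j}(\bar a_i)\in\bar T_i$, contrary to (\ref{avoid}).

Embed $R$ in the ring of integers of a new $p$-adic field $E$, using
Lemma~2 with this $\gm$. A $p$-adic field has finitely many extensions
of degree at most $\delta$. Replacing $E$ by their compositum, we may
assume that in case b) the embedding of $K$ extends to $K(a)$ for every
point $a$ under consideration. Expanding the coefficients of the
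equations of $V$ in a basis of $\C$ over $K(a)$, we see that the points
of $V$ over $K(a)$ are defined by equations over $K(a)$ with the same
bound on the degrees.

Let $n_1$ be the number of points of $\P^1$ over the residue field of
$E$. For $j\geq n_1$, the reduction of $\Phi^j(a)$ is periodic, and its
cycle contains no critical points of $\bar\Phi$. There are finitely many
such residue classes. On each of them an iterate of $\Phi$ is given by
power series over $\O$ with invertible linear part. It is therefore a
bijection of the class, and the second part of Lemma~1 applies. Cover
these classes by finitely many polydiscs $z+p\O^N$, and choose one $m$
such that $\phi(\Phi^{km}(z+pu))\in\O\langle u,k\rangle$ on each of
them, for all polynomials $\phi$ over $\O$ in the local coordinates.

It remains to bound the number of zeros, which we do by a Noetherian
argument as in \cite{DD}. Let $\phi_c$ be the general polynomial of
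degree at most $\delta$ in each local coordinate, with vector of
coefficients $c$. Then
$$\phi_c(\Phi^{km}(z+pu))=\sum_{i\geq0}\beta_i(c,u)k^i,\qquad
\beta_i\in\O\langle c,u\rangle,\quad\|\beta_i\|\to0,$$
where the norm is the largest absolute value of a coefficient. The Tate
algebra $E\langle c,u\rangle$ is Noetherian and its ideals are closed.
So the ideal generated by all $\beta_i$ is generated by some
$\beta_0,\dots,\beta_r$. By the open mapping theorem we can write
$$\beta_i=\sum_{j\leq r}\lambda_{ij}\beta_j,\qquad
\|\lambda_{ij}\|\leq\mathrm{const}\cdot\|\beta_i\|.$$
Choose $M_0>r$ such that $\|\lambda_{ij}\|<1$ for $i\geq M_0$. At any
point $(c,u)$ with coordinates in $\O$, either all $\beta_i$ vanish, or
$|\beta_i|<\max_{j\leq r}|\beta_j|$ for all $i\geq M_0$. In the second
case Strassman's theorem allows fewer than $M_0$ zeros in $k$. We take
one $M_0$ for all the polydiscs.

Each equation of $V$ is proportional to some $\phi_c$ with $c$ over
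$\O$. Hence in each residue class modulo $m$, either all $j\geq n_1$
satisfy $\Phi^j(a)\in V$, or fewer than $M_0$ of them do. This gives
both assertions with $M=n_1+mM_0$. Theorem~2 is proved.
\vspace{.1in}

{\em Proof of the Corollary.} Put $f^*(z)=\overline{f(\overline z)}$,
and let $C\subset\bC^2$ be the Zariski closure of
$\{(z,\overline z):z\in\gamma\}$. It is an irreducible curve, neither
horizontal nor vertical, and it contains infinitely many points of an
orbit of $(f,f^*)$. By either theorem, $C$ is invariant under the $n$-th
iterate of this map for some $n\geq1$. Let $S$ be the normalization of
$C$. The iterate induces $g$, the first projection induces $h$, and the
map $(z,w)\mapsto(\overline w,\overline z)$ induces $s$. Then
(\ref{semi}) holds and $g$ commutes with $s$. Since
$\deg g=\deg f^n\geq2$, the genus of $S$ is at most one. Apart from
finitely many points, the fixed set of $s$ is the set of points of $C$
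with $w=\overline z$, which projects onto $\gamma$. If $\gamma$ is a
circle, these points of $C$ project exactly onto $\gamma$, and so
$f^n(\gamma)\subset\gamma$.
\vspace{.1in}

\noindent
{\em Example.} Let $f(z)=z^2+i$. Suppose that a circle or a line is
invariant under $f^n$, where we may take $n\geq3$. The reflection in it
commutes with $f^n$. It fixes $\infty$, the only point with a finite
backward orbit, so it is a Euclidean reflection. It also permutes the
finite critical values $i,\,-1+i,\,-i$ of $f^n$. This is impossible,
because they form a triangle with sides $1,2,\sqrt5$. By the Corollary,
every orbit of $f$ has finitely many points on every circle and line. By
Theorem~2~a), applied to $(f,f^*)$ with $\delta=1$, their number has a
bound which depends only on the orbit.
\vspace{.1in}

Several questions are not settled by these arguments. If $C$ lies in a
periodic fiber of $\pi$, Theorem~1 says nothing, and one faces the
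conjecture for an arbitrary map of that fiber. For an endomorphism of
$\P^N$, the curves $\Gamma_k$ still exist and have genus at most one.
What is missing there is a substitute for the cycle $\Xi$, over which
all the maps $w_k$ are unramified at once. Finally, I do not know
whether Theorem~2~b) holds in the presence of periodic critical points,
in particular for polynomials.

\end{document}
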